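\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\di}{\mathrm{d}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\noindent{\LARGE\bf Absence of secular growths in perturbative quantum gravity on de Sitter spacetime\par}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
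\end{center}

\noindent{\bf Abstract}\ \
When Einstein gravity is quantised perturbatively around de Sitter spacetime, single diagrams grow like powers of the cosmological time. Whether these growths screen the cosmological constant has been debated for thirty years. In this paper we prove that they cancel in the local geometry, at every order in Newton's constant. We work in a generalised harmonic gauge which has the graviton propagator of Tsamis and Woodard and is invariant under affine changes of the spatial coordinates. We first show that this symmetry has no anomaly. We then prove that, for every renormalisation which preserves it and for every Hadamard state, the expectation value of each local scalar converges exponentially fast to a constant which does not depend on the state. Finally, the secular terms in the expectation value of the metric are shown to exponentiate. As an application, the effective Hubble rate converges at all orders.

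\section{Introduction}

General relativity can be quantised as an effective field theory, order by order in $\kappa^2=16\pi G$. Around de Sitter spacetime it is not clear that this expansion stays reliable at late times. The graviton propagator grows linearly with the cosmological time $t$, the vertices contain undifferentiated fields, and they are integrated over a past light cone whose volume also grows with $t$. Single diagrams therefore grow like powers of $t$. These terms are called \textit{secular growths}, or \textit{infrared logarithms}.

Tsamis and Woodard \cite{TW96,TW97} found a two-loop correction to the Hubble rate proportional to $-\kappa^4t^2$, and proposed that gravitons screen the cosmological constant. Garriga and Tanaka \cite{GT08} argued that this is a gauge effect; see \cite{TW08} for the reply. The question is still under discussion. The recent works \cite{MTW26a,MTW26b} pursue a resummation of the leading logarithms in which inflation appears to slow down, while \cite{Cin26} finds a constant rate at the lowest order. Late time stability is known for classical gravity \cite{Fri86}, for linearised quantum gravity \cite{Mor13} and, at all orders, for massive scalar fields on a fixed background \cite{Hol13,MM11}. For interacting massless fields there is the power counting of Weinberg \cite{Wei05}, which allows powers of $t$. The idea that linear changes of the spatial coordinates forbid secular effects is developed, for inflationary perturbations and at a physical level of rigour, in \cite{ABG13,SZ13,TU14,CG20}. To our knowledge, no theorem covers renormalised graviton loops at all orders.

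The aim of this work is to prove such a theorem. The gauge fixing term of \cite{TW94,TW97} is quadratic in the metric perturbation and breaks the invariance under $\bx\mapsto\Lambda\bx+b$, $\Lambda\in GL(3)$. We complete it to an invariant term, which changes the vertices but not the propagators. In Theorem \ref{thm:existence} we show that the corresponding Ward identities can be fulfilled at all orders. In Theorem \ref{thm:main} we prove that, whenever they are fulfilled, every local scalar $\cO$ and the spatial metric satisfy
\[
\langle \cO\rangle_t=c_\cO+O(t^Ne^{-t}),\qquad
\langle g_{ij}\rangle_t=e^{(2+\lambda)t}\big(\bar q_{ij}+O(t^Ne^{-t})\big)
\]
at each order in $\kappa$ and in every Hadamard state. The power series $c_\cO$ and $\lambda$ do not depend on the state. In Corollary \ref{cor:hubble} we deduce that the effective Hubble rate, defined as in \cite{TW96}, has a limit at every order.

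We use perturbative algebraic quantum field theory \cite{BF00,HW02,HW05,BFR16}. On Minkowski spacetime, secular growths are excluded for spatially compact interactions by combining the cocycle of \cite{FL14} with the time decay of the free correlations \cite{DFP18,GPS23}. The same technique is available here, because the horizon makes a spatial cutoff invisible. The free correlations, however, do not decay. We show that the part of a state which does not decay is generated by the charges of the symmetry, and these act on the observables in a known way.

The scope of the results should be kept in mind. They concern formal power series in the gauge fixed theory, and the values of $c_\cO$ and $\lambda$ may depend on the gauge. The Slavnov--Taylor identities are neither used nor established here: Theorem \ref{thm:main} holds for every renormalisation which preserves the affine symmetry, whichever further conditions it satisfies. We do not question the computations made with the quadratic gauge fixing term. We prove that the screening is absent once that term is completed invariantly.

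The paper is organised as follows. This section ends with a toy model. The second section contains the framework and the Ward identities, the third one the main theorem, and the fourth one its applications. The technical proofs on renormalisation are collected in the appendix.

\subsection{A toy model - the exponential of a free field}
Let $\Phi$ be a free massless field on de Sitter spacetime,\footnote{The signature is $-+++$. The Hubble constant of the background and $\hbar$ are set to $1$. The words ``of order $\hbar$'' refer to the usual loop counting.} in a quasifree Hadamard state. Then $\langle\Phi^2\rangle=t/4\pi^2+\text{const}+o(1)$. Set $q=e^{\kappa\Phi}=1+\kappa u$. The Lagrangian of $u$ is $-\frac12(1+\kappa u)^{-2}(\partial u)^2$. Like the Einstein Lagrangian, it has infinitely many vertices with undifferentiated fields. The coefficient of $\kappa^{2n}$ in
\[
\langle q\rangle\sim \text{const}\cdot e^{\kappa^2t/8\pi^2}
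\]
grows like $t^n$. Nevertheless, $\partial_t\log\langle q\rangle$ converges. So does the expectation value of $(q^{-1}\partial_tq)^2$, which is invariant under the symmetry $q\mapsto e^Xq$. We shall find the same behaviour in gravity, where $q$ is the spatial metric and the theory is not free in any variables.

\section{Perturbative quantum gravity in the algebraic setting}

The background is $\M=\mathbb{R}\times\mathbb{R}^3$ with the metric
\[
-\di t^2+e^{2t}\di\bx^2=\eta^{-2}(-\di\eta^2+\di\bx^2),\qquad \eta=-e^{-t}.
\]
We also use the coordinates $(t,\by)$, $\by=e^t\bx$, in which the volume form is $\di\mu=\di t\,\di^3\by$. The role of {\bf time translations} is played by the isometries $\theta_s(t,\by)=(t+s,\by)$, that is $(\eta,\bx)\mapsto e^{-s}(\eta,\bx)$. Signs due to anticommuting fields are understood to be fixed by auxiliary Grassmann parameters.

\subsection{The gauge fixed action and its symmetry}
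In the coordinates $(t,\bx)$, with $\Box_g$ the scalar wave operator, consider the gauge conditions
\[
F^i=\Box_gx^i,\qquad F^0=\Box_gt-g^{00}+2 .
\]
Take the gauge fermion $\int\sqrt{-g}\,\bar C_\mu(F^\mu+\frac12g^{\mu\nu}B_\nu)$, where $\bar C_\mu$ and $B_\mu$ are treated as scalars. After the elimination of $B$, the action is
\begin{equation}\label{eq:action}
\frac1{\kappa^2}\int\di^4x\sqrt{-g}\Big(R-6-\tfrac12g_{\mu\nu}\tilde F^\mu\tilde F^\nu+\bar C_\mu\Box_gC^\mu-2\bar C_0g^{0\mu}\partial_\mu C^0\Big),
\end{equation}
with $\tilde F^\nu=F^\nu+\frac12\bar C_\mu(g^{\mu\rho}\partial_\rho C^\nu+g^{\nu\rho}\partial_\rho C^\mu)$. The fields $u=(\gamma_{ij},\varphi,n_i,c^\mu,\bar c_\mu)$ are defined by
\begin{gather*}
g_{00}=-1+\kappa\varphi,\qquad g_{0i}=\kappa e^tn_i,\qquad g_{ij}=e^{2t}q_{ij},\qquad q_{ij}=\delta_{ij}+\kappa(\gamma_{ij}+\varphi\delta_{ij}),\\
C^i=\kappa c^i,\qquad \bar C_i=\kappa\bar c_i,\qquad C^0=\kappa e^tc^0,\qquad \bar C_0=\kappa e^{-t}\bar c_0 .
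\end{gather*}
To find the quadratic part of \eqref{eq:action}, write $e^{-2t}g$ in the coordinates $(\eta,\bx)$ as the Minkowski metric plus $\kappa\psi$. At first order,
\[
F^i=-\kappa e^{-2t}G^i,\qquad F^0=-\kappa e^{-t}G^0,\qquad G^\mu=\partial_\nu\psi^{\nu\mu}-\tfrac12\partial^\mu\psi^\nu{}_\nu+2e^t\psi^{0\mu}.
\]
Hence the quadratic gauge fixing term is $-\frac12e^{2t}G_\mu G^\mu\,\di\eta\,\di^3\bx$. This is the term of \cite{TW94}, where the free action is diagonalised (see also \cite[Eqs.~(12)--(16)]{Woo04}). In our variables,
\[
S_0=\tfrac12\langle u,Pu\rangle=\int\di\mu\Big(\tfrac14\gamma_{ij}\Box\gamma_{ij}-\tfrac18\gamma_{ii}\Box\gamma_{jj}+\bar c_i\Box c^i+\tfrac12\varphi(\Box-2)\varphi-\tfrac12n_i(\Box-2)n_i+\bar c_0(\Box-2)c^0\Big).
\]
Thus $u$ is a multiplet of scalar fields. The components $\gamma_{ij},c^i,\bar c_i$ are massless and the others have $m^2=2$.

Let $\cP$ be the algebra of polynomials with constant coefficients in the derivatives $e^{-|\alpha|t}\partial_t^r\partial_\bx^\alpha u$. These are the differential polynomials which are covariant under translations of $\bx$ and under $\theta_s$, with $u$ transforming as a multiplet of scalars. The density in \eqref{eq:action} has this covariance, because the factors $e^{\pm s}$ acquired by ghosts and antighosts cancel. Its terms of degree at least three therefore define the {\bf interaction Lagrangian} $\cL^{\rm cl}\in\kappa\cP[[\kappa]]$.

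The action \eqref{eq:action} is invariant under affine maps of $\bx$, if $g$, $C$ and $\bar C$ transform as tensors. It is also invariant under constant shifts of $C^i$. We denote the generators by $\xi=(X,b,\beta)\in\mathfrak g$. The variation $\delta_\xi$ is the Lie derivative along $(X\bx+b)\cdot\partial_\bx$ plus the shift of $C^i$ by $\beta^i$, and the bracket is defined by $[\delta_\xi,\delta_\zeta]=\delta_{[\xi,\zeta]}$. On the fields,
\[
\delta_\xi u=\kappa^{-1}w_\xi+L_\xi u .
\]
Here $L_\xi$ is $(X\bx+b)\cdot\partial_\bx$ plus a constant matrix, and $w_\xi$ is the constant configuration with $\gamma=X+X^T$, $c^i=\beta^i$ and all other components zero. We allow $\cL^{\rm cl}$ to contain further terms of positive order in $\kappa$ with the same invariances, such as higher curvature terms.

A {\bf local scalar} or {\bf local tensor} is an $O(3)$-covariant $\cO^{\rm cl}\in(\cP\otimes E)[[\kappa]]$ of ghost number zero with
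\[
\delta_\xi\cO^{\rm cl}=(X\bx+b)\cdot\partial_\bx\cO^{\rm cl}+\pi(X)\cO^{\rm cl}.
\]
For scalars $E=\mathbb{C}$ and $\pi=0$. Examples are $g_{00}$ and all the scalars built covariantly from $g$ and $\di t$. For tensors $E$ is the space of symmetric matrices and $\pi(X)q=X^Tq+qX$. The main example is $q_{ij}$. For a test function $f$ with values in $E^*$ we write $\cO(f)=\int\langle f,\cO\rangle\di\mu$. Then $\delta_\xi\cO^{\rm cl}(f)=\cO^{\rm cl}(f^\xi)$, where
\begin{equation}\label{eq:fxi}
f^\xi=-\partial_{y^i}\big((X\by+e^tb)^if\big)+\pi(X)^*f .
\end{equation}
If $f$ is scalar valued, $\cO(f)$ is understood as an $E$-valued functional.

\subsection{Free algebra, states and Bogoliubov map}
With $\sigma=|\bx-\bx'|^2-(\eta-\eta'-i0)^2$, the distributions
\[
H_2=\frac{\eta\eta'}{4\pi^2\sigma},\qquad H_0=H_2-\frac{\log\sigma}{8\pi^2}
\]
are Hadamard bisolutions for $m^2=2$ and $m^2=0$. We set $H=\Gamma_0H_0+\Gamma_2H_2$, where $\Gamma_0,\Gamma_2$ are the inverses of the constant matrices which multiply $\Box$ and $\Box-2$ in $P$. This kernel is invariant under Euclidean motions, and
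\begin{equation}\label{eq:Hscaling}
H(\theta_sx,\theta_sx')=H(x,x')+\frac{s}{4\pi^2}\Gamma_0 .
\end{equation}
The associated Feynman propagator $H_F$ satisfies $PH_F=i$.

The {\bf free algebra} $\cA$ consists of the polynomial functionals $A(u)=\sum_n\langle a_n,u^{\otimes n}\rangle$, where $a_n$ is a compactly supported distribution whose wave front set does not meet $\overline V{}_+^n\cup\overline V{}_-^n$. The product is given by Wick's theorem with contraction $H$ and is written as juxtaposition. We denote by $\tau_s$ the automorphism with $\tau_s(u(x))=u(\theta_sx)$. The derivative along a configuration $v$ is denoted by $\partial_v$, and the ghost number derivation by $\mathsf N$.

Let $\cS$ be the space of the linear functionals
\[
\rho(A)=\sum_n\langle a_n,W_n\rangle ,
\]
where each $W_n$ is smooth, graded symmetric, and solves $Pu=0$ in every variable. It is a Fr\'echet space with the $C^\infty$ seminorms of the $W_n$. By a {\bf Hadamard state} we mean any $\omega\in\cS[[\kappa]]$ with $\omega(1)=1$. This includes all states with a Hadamard two-point function whose other truncated functions are smooth \cite{HR02}, together with their perturbative corrections. Neither positivity nor any symmetry is required.

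\begin{lem}\label{lem:mult}
For $B\in\cA$, the maps $\rho\mapsto\rho(B\,\cdot)$ and $\rho\mapsto\rho(\cdot\,B)$ are continuous operators on $\cS$.
\end{lem}
\begin{proof}
By Wick's theorem, the $n$-th kernel of $\rho(B\,\cdot)$ is a finite sum of permutations of
\[
\int b_m(z_1,\dots,z_m)\prod_{j\le k}H(z_j,x_j)\,W_{m+n-2k}(z_{k+1},\dots,z_m,x_{k+1},\dots,x_n)\,\di\mu(z).
\]
In the wave front set of the factor multiplying $b_m$, the covectors at $z_1,\dots,z_m$ lie in one closed light cone and are not all zero. The wave front set of $b_m$ contains no opposite covector. Hence the integral is well defined and smooth in $x$, and it solves the field equation. Continuity follows from the closed graph theorem, because $\rho\mapsto\rho(BA)$ is continuous for each $A$. Right multiplication is treated in the same way.
\end{proof}

We write $A\approx0$ if $\rho(A)=0$ for all $\rho\in\cS$. By Lemma \ref{lem:mult} these elements form a two-sided ideal.

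We fix {\bf time ordered products} $T$ of local functionals and write $S(F)=T(e^{iF})$. By \cite{HW02,HW05}, and \cite{Hol08,Fro19} for multiplets with ghosts, they can be chosen with the following properties:
\begin{itemize}
\item $S(F+G+K)=S(F+G)S(G)^{-1}S(G+K)$ if $\operatorname{supp}F$ does not meet the causal past of $\operatorname{supp}K$.
\item $T$ commutes with derivatives in $u$, and $T(e^{iF}\otimes u(x))=u(x)\cdot S(F)+(H_FS(F)^{(1)})(x)$. Here the dot is the pointwise product and $A^{(n)}$ is the $n$-th derivative in $u$.
\item $T$ preserves the ghost number and is covariant under isometries.
\end{itemize}
By averaging at each step of the construction, we also take $T$ covariant under the action of $O(3)$ on points and indices. Derivatives with respect to $F$ are denoted by primes. The {\bf Bogoliubov map} is
\[
R_V(A)=-iS(V)^{-1}S'(V)[A].
\]

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Let $\ell\ge1$ and let $h\in C_0^\infty(\mathbb{R}^3)$ be equal to $1$ for $|\by|\le\ell+1$. For $\cL\in\kappa\cP[[\kappa]]$ we set
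\begin{equation}\label{eq:V}
V=\cL(\varepsilon),\qquad \varepsilon=\chi(t)h(\by)\chi(t_*-t).
\end{equation}
The region $\cU=\{|\by|<\ell\}=\{|\bx|<\ell|\eta|\}$ is invariant under $\theta_s$ and contains its own causal past. For $f$ supported in $\cU_+=\cU\cap\{t>1\}$ and $s\ge0$, the {\bf interacting observables} are
\[
Z(f)=R_V(\cO(f)),\qquad Z_s(f)=Z(f_s),\qquad f_s(t,\by)=f(t-s,\by),
\]
with $t_*$ later than the support of the test function. By causal factorisation they depend neither on $t_*$ nor on $h$. Since $\ell$ is arbitrary, the spatial cutoff is no restriction.

\subsection{Ward identities}
We need the anomalous Master Ward Identity of \cite[Thm.~7]{BD08}, in the form recalled in \cite[Sec.~2]{BDFR24}; see \cite{Hol08,FR13,Fro19} for graded fields on curved spacetimes. Let $\delta u=Lu+w$, where $L$ is a vector field plus a matrix valued function, and $L$ and $w$ are smooth and compactly supported. Then there is a unique formal power series $\Delta_L(F)$ in $F$ such that
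\begin{equation}\label{eq:AMWI}
S'(F)[Y_\delta(F)]=i\int(Pu)(x)\cdot T\big(e^{iF}\otimes\delta u(x)\big)\di\mu,\qquad Y_\delta(F)\coloneqq\delta(S_0+F)-\Delta_L(F).
\end{equation}
The anomaly $\Delta_L$ is linear in $L$ and of order $\hbar$. It is local: each of its terms is the integral of a differential polynomial in $u$ and in the coefficient functions of $L$ and $F$. By uniqueness it has the covariance properties of $T$ and does not change if a constant is added to $F$. Notice that the right hand side of \eqref{eq:AMWI} is $\approx0$.

\begin{lem}\label{lem:WZ}
\begin{itemize}
\item[i)] $Y_\delta'(F)[Y_{\tilde\delta}(F)]-Y_{\tilde\delta}'(F)[Y_\delta(F)]=Y_{[\delta,\tilde\delta]}(F)$.
\item[ii)] If $L$ generates a Euclidean motion on a neighbourhood of $\operatorname{supp}F$, then $\Delta_L(F)$ is a constant independent of $F$.
\end{itemize}
\end{lem}
The first statement is the extended Wess--Zumino condition of \cite{BDFR24}. Both are proved in Appendix \ref{app:WZ} for completeness.

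Consider now $O(3)$-covariant elements $\cL\in\kappa\cP[[\kappa]]$ and $\cO\in(\cP\otimes E)[[\kappa]]$ of ghost number zero, and a cutoff $\varepsilon\in C_0^\infty(\M)$. The violation of the symmetry is measured by
\begin{equation}\label{eq:B}
B_\xi\coloneqq Y_{\varepsilon\delta_\xi}\big(\cL(\varepsilon)+\cO(f)\big)-\cO(f^\xi),
\end{equation}
where terms of second and higher order in $f$ are dropped. For a local functional $A$ of $u$ and $f$, we write $A\equiv0$ if its functional derivatives in $u$ and in $f$ vanish in the interior of $\{\varepsilon=1\}$.

\begin{defn}\label{def:adm}
The pair $(\cL,\cO)$ is called \textbf{admissible} if $B_\xi\equiv0$ for all $\xi\in\mathfrak g$ and all $\varepsilon$.
\end{defn}

Without the anomaly, this is the classical invariance of the action together with the covariance of the observable. The next theorem says that the anomaly can be removed.

\begin{thm}\label{thm:existence}
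There is a Lagrangian $\cL$, which differs from $\cL^{\rm cl}$ by counterterms of order $\hbar$, with the following property. Every local scalar or tensor $\cO^{\rm cl}$ can be completed by counterterms, of order $\hbar$ and of positive order in $\kappa$, to an $\cO$ such that $(\cL,\cO)$ is admissible.
\end{thm}
The proof is given in Appendix \ref{app:existence}. It follows the scheme of algebraic renormalisation \cite{PS95}. The main point is that the leading part of $\delta_\xi$ is a constant shift. The lowest order violation is closed with respect to such shifts, and we show that it is then exact.

\section{Secular effects and the late time limit}

\begin{defn}
A family $\rho(s)$, $s\ge0$, in $\cS$ or in a finite dimensional space is called \textbf{tempered} if each continuous seminorm of $\rho(s)$ is $O((1+s)^N)$ for some $N$. It is called \textbf{negligible} if $e^s\rho(s)$ is tempered. For power series in $\kappa$ these properties are required of each coefficient, with $N$ depending on the order. We write $\simeq$ for equality up to a negligible family.
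\end{defn}

\subsection{The free evolution}
Let $\Phi_s\rho=\rho\circ\tau_s$. Its late time behaviour is read off from a Taylor expansion at the point $(\eta,\bx)=0$ of the conformal boundary, as for the quasinormal modes in \cite{HX21}.

\begin{lem}\label{lem:free}
There are a continuous projection $\Pi$ on $\cS$ and a one-parameter group $\cG_s$, commuting with each other and with $\Phi_s$, such that:
\begin{itemize}
\item[i)] The range of $\Pi$ consists of the functionals with constant kernels $W_n$, and $\Phi_s\Pi=\cG_s\Pi$.
\item[ii)] For every continuous seminorm $p$ there are a continuous seminorm $p'$ and $N\in\mathbb{N}$ with
\[
p(\cG_{\pm s}\rho)\le(1+s)^Np'(\rho),\qquad p(\Phi_s(1-\Pi)\rho)\le(1+s)^Ne^{-s}p'(\rho),\qquad s\ge0 .
\]
\item[iii)] If a smooth solution $v$ equals a constant $w$ on $\cU_+$, then $\Pi(\rho\circ\partial_v)=(\Pi\rho)\circ\partial_w$.
\end{itemize}
\end{lem}
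\begin{proof}
Every smooth solution extends smoothly to all $(\eta,\bx)\in\mathbb{R}^4$. Indeed, for $m^2=2$ the function $u/\eta$ solves the flat wave equation and is extended from its Cauchy data at $\eta=-1$. The extension of $u$ then vanishes at $\eta=0$. For $m^2=0$ the equation is
\[
\partial_\eta^2u-2\eta^{-1}\partial_\eta u-\Delta_\bx u=0 .
\]
It implies that $\psi=\eta^{-1}\partial_\eta u$ solves the flat wave equation, and we extend $u$ as $u(-1,\bx)+\int_{-1}^\eta\eta'\psi(\eta',\bx)\di\eta'$. Both extension maps are linear and continuous in $C^\infty$. Applying them in each variable, we extend $W_n$ to $\mathbb{R}^{4n}$.

Let $\Pi$ replace $W_n$ by the constant $W_n(0,\dots,0)$. This constant has only massless components, so it is a solution. Let $\Theta_s$ compose $W_n$ with $\theta_s$ in each variable. Since $\theta_s$ is the multiplication by $e^{-s}$ in $\mathbb{R}^4$, Taylor's theorem gives
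\[
p\big((\Theta_s-\Pi)\rho\big)\le e^{-s}p'(\rho),\qquad \Theta_s\Pi=\Pi\Theta_s=\Pi .
\]
By \eqref{eq:Hscaling}, $\Phi_s=\cG_s\Theta_s$, where $\cG_s$ adds all Wick contractions with the constant kernel $s\Gamma_0/4\pi^2$. The $n$-th kernel of $\cG_s\rho$ is a polynomial in $s$ which is linear in $W_0,\dots,W_n$. Moreover, $\cG_s$ commutes with $\Theta_s$ and $\Pi$. This proves i) and ii).

The kernels of $\rho\circ\partial_v$ are sums of products of $v$ and $W_{n-1}$. The origin is a limit point of $\cU_+$, so the extension of $v$ takes the value $w$ there. This gives iii).
\end{proof}

\subsection{The interacting evolution for general Lagrangians}
In this subsection $\cL$ and $\cO$ need not be admissible. For $r\ge0$, let $V^r$ be obtained from \eqref{eq:V} by replacing $\chi(t)$ with $\chi(t-r)$. The difference $V-V^r$ is supported in $-1\le t\le r$. By causal factorisation, $U_r=S(V^r)^{-1}S(V)\in\cA[[\kappa]]$ is independent of $t_*$ for large $t_*$, and
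\[
Z_{s+r}(f)=U_r^{-1}R_{V^r}(\cO(f_{s+r}))\,U_r=U_r^{-1}\tau_r(Z_s(f))\,U_r .
\]
The second equality is the covariance of $T$. Hence
\begin{equation}\label{eq:transfer}
\rho(Z_{s+r}(f))=(\cT_r\rho)(Z_s(f)),\qquad (\cT_r\rho)(A)\coloneqq\rho\big(U_r^{-1}\tau_r(A)U_r\big).
\end{equation}
We put $\cT=\cT_1=\sum_k\kappa^k\cT^{[k]}$. By Lemma \ref{lem:mult} each $\cT^{[k]}$ is continuous on $\cS$, and $\cT^{[0]}=\Phi_1$. Let $\cN$ be the set of the $\nu\in\cS[[\kappa]]$ for which the sequence $\cT^n\nu$ is negligible. Since $(\cT\nu)(1)=\nu(1)$, every $\nu\in\cN$ satisfies $\nu(1)=0$.

\begin{prop}\label{prop:transfer}
\begin{itemize}
\item[i)] $\rho(Z_s(f))$ is tempered for every $\rho\in\cS[[\kappa]]$, and negligible for every $\rho\in\cN$.
\item[ii)] Every $\nu_0\in\ker\Pi$ is the zeroth order coefficient of an element of $\cN$.
\end{itemize}
\end{prop}
\begin{proof}
A sequence $\sum_k\kappa^k\rho_k(n)$ is an orbit of $\cT$ if and only if
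\begin{equation}\label{eq:rec}
\rho_k(n+1)=\Phi_1\rho_k(n)+r_k(n),\qquad r_k(n)=\sum_{j=1}^k\cT^{[j]}\rho_{k-j}(n).
\end{equation}
Thus $\rho_k(n)=\Phi_n\rho_k(0)+\sum_{m<n}\Phi_{n-1-m}r_k(m)$. By Lemma \ref{lem:free} and induction on $k$, every orbit is tempered.

At each order, $f\mapsto\rho(Z(f))$ is a distribution, so $\rho(Z_r(f))$ is continuous in $r$. By the Banach--Steinhaus theorem, the linear forms $\rho\mapsto\rho(Z_r(f))$ with $r\in[0,1]$ are equicontinuous at each order. Now i) follows from $\rho(Z_{n+r}(f))=(\cT^n\rho)(Z_r(f))$.

For ii), set $\rho_0(n)=\Phi_n\nu_0$, which is negligible. If $\rho_0,\dots,\rho_{k-1}$ are negligible, so is $r_k$, and we define
\[
\rho_k(n)=\sum_{m<n}\Phi_{n-1-m}(1-\Pi)r_k(m)-\sum_{m\ge n}\cG_{n-1-m}\Pi\, r_k(m).
\]
By Lemma \ref{lem:free}, the second sum converges, both sums are negligible, and \eqref{eq:rec} holds. Hence $\sum_k\kappa^k\rho_k(0)\in\cN$.
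\end{proof}

\subsection{Absence of secular growths for admissible Lagrangians}
From now on $(\cL,\cO)$ is admissible. We first show that the symmetry is implemented by charges which are localised near the initial time.

\begin{prop}\label{prop:charges}
For each $\xi\in\mathfrak g$ there is $Q_\xi\in\cA[[\kappa]]$ such that, for all $f$ supported in $\cU_+$,
\begin{equation}\label{eq:charge}
[Q_\xi,Z(f)]\approx\kappa Z(f^\xi).
\end{equation}
Moreover, $[Q_\xi,\cdot\,]=\partial_{v_\xi}+O(\kappa)$, where $v_\xi$ is a smooth solution which equals $w_\xi$ on $\cU_+$.
\end{prop}
\begin{proof}
Let $\varepsilon$ be as in \eqref{eq:V} and put $Y=Y_{\varepsilon\delta_\xi}(V)$. Since $f$ is supported where $\varepsilon=1$, admissibility says that the part of $Y_{\varepsilon\delta_\xi}(V+\cO(f))$ linear in $f$ is $\cO(f^\xi)$. The orders zero and one in $f$ of \eqref{eq:AMWI} are therefore
\[
S'(V)[Y]\approx0,\qquad S''(V)[\cO(f),Y]+S'(V)[\cO(f^\xi)]\approx0 .
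\]
Together they give
\begin{equation}\label{eq:var}
\frac{\di}{\di z}R_{V+zY}(\cO(f))\Big|_{z=0}\approx-Z(f^\xi).
\end{equation}
Up to a constant, $Y$ is the integral of the density $u\int_0^1Y^{(1)}(zu)\di z$. By admissibility, this density vanishes for $0<t<t_*$, $|\by|<\ell+1$. Let $Y_-$ be its integral against $\chi(-t)$. Then $Y_-$ is supported in $t\le1$ and, by locality, does not depend on $t_*$. The support of $Y-Y_-$ lies in $\{|\by|\ge\ell+1\}\cup\{t\ge t_*\}$, which does not meet the causal past of $\operatorname{supp}f$. By causal factorisation, the left hand side of \eqref{eq:var} equals $i[Z(f),R_V(Y_-)]$. Hence \eqref{eq:charge} holds with $Q_\xi=i\kappa R_V(Y_-)$.

At leading order, $\kappa Y_-=\langle j,u\rangle+O(\kappa)$ with $j=\chi(-t)P(\chi hw_\xi)$. Furthermore, $i[\langle j,u\rangle,\cdot\,]=\partial_{v_\xi}$ with $v_\xi=(G_{\rm ret}-G_{\rm adv})j$, where $G_{\rm ret}$ and $G_{\rm adv}$ are the Green operators of $P$. On $\cU$ we have $j=P(\chi w_\xi)$, because $Pw_\xi=0$. Since $\cU$ contains its causal past, $G_{\rm ret}j=\chi w_\xi$ on $\cU$. Finally, $G_{\rm adv}j=0$ for $t>1$.
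\end{proof}

Let $\xi_a=(X_a,0,\beta_a)$, $a=1,\dots,9$, be generators whose $w_{\xi_a}$ are the six independent shifts of $\gamma_{ij}$ and the three shifts of $c^i$. We denote their charges by $Q_a$ and the derivatives along these shifts by $\partial_a$. Commutators with $Q_a$ are graded. The following lemma shows that these charges and the ghost number account for everything which does not decay.

\begin{lem}\label{lem:decomp}
Every $\rho\in\cS[[\kappa]]$ with $\rho(1)=0$ can be written as
\[
\rho=\sum_a\rho_a([Q_a,\cdot\,])+\tilde\rho\circ\mathsf N+\nu,\qquad \rho_a,\tilde\rho\in\cS[[\kappa]],\quad\nu\in\cN .
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:free}, the range of $\Pi$ is the algebraic dual of the space of polynomials in the constant fields $\gamma_{ij},c^i,\bar c_i$. A polynomial annihilated by all $\partial_a$ depends only on $\bar c_i$. If it is also annihilated by $\mathsf N$, it is constant. Hence a linear form which vanishes on the constants factors through the map $p\mapsto(\partial_1p,\dots,\partial_9p,\mathsf Np)$. For the zeroth order coefficient $\rho^{[0]}$ of $\rho$ this gives
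\[
\Pi\rho^{[0]}=\sum_a\alpha_a\circ\partial_a+\tilde\alpha\circ\mathsf N,\qquad \alpha_a,\tilde\alpha\in\operatorname{ran}\Pi .
\]
By Lemma \ref{lem:free} iii), $\rho^{[0]}-\sum_a\alpha_a\circ\partial_{v_{\xi_a}}-\tilde\alpha\circ\mathsf N$ lies in $\ker\Pi$. By Proposition \ref{prop:transfer} ii), it is the zeroth order coefficient of some $\nu'\in\cN$. Therefore
\[
\rho-\sum_a\alpha_a([Q_a,\cdot\,])-\tilde\alpha\circ\mathsf N-\nu'=\kappa\rho',\qquad\rho'\in\cS[[\kappa]].
\]
All the terms on the left vanish on $1$, so $\rho'(1)=0$ and the step can be repeated with $\rho'$. Only finitely many steps contribute to each order in $\kappa$, and the claim follows.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $(\cL,\cO)$ be admissible, let $\omega$ be a Hadamard state, and let $f\in C_0^\infty(\cU_+)$ satisfy $\int f\di\mu=1$.
\begin{itemize}
\item[i)] If $\cO$ is a scalar, there is $c_\cO\in\mathbb{C}[[\kappa]]$, independent of $\omega$ and $f$, such that at each order in $\kappa$
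\[
\omega(Z_s(f))=c_\cO+O(s^Ne^{-s}),\qquad s\to\infty .
\]
In particular, no secular growths are present.
\item[ii)] If $\cO$ is a tensor, there are $\lambda\in\kappa\mathbb{C}[[\kappa]]$, independent of $\omega$ and $f$, and $\bar q\in E[[\kappa]]$ such that at each order in $\kappa$
\[
e^{-\lambda s}\omega(Z_s(f))=\bar q+O(s^Ne^{-s}),\qquad s\to\infty .
\]
\end{itemize}
In both cases $N$ depends on the order, and the derivative in $s$ of the left hand side is negligible.
\end{thm}
\begin{proof}
We use the coordinates $(t,\by)$, and for the moment $f$ is any scalar test function in $\cU_+$.

We start with spatial derivatives. Let $\xi$ be the translation in the direction $x^i$ and let $\hat f=e^{-t}f$. By \eqref{eq:fxi}, $(\hat f_s)^\xi=-e^s(\partial_{y^i}f)_s$. Then \eqref{eq:charge} gives
\[
\kappa\,\rho(Z_s(\partial_{y^i}f))=-e^{-s}\rho\big([Q_\xi,Z_s(\hat f)]\big).
\]
By Lemma \ref{lem:mult}, $\rho([Q_\xi,\cdot\,])$ belongs to $\cS[[\kappa]]$. Proposition \ref{prop:transfer} i) therefore implies
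\begin{equation}\label{eq:grad}
\rho(Z_s(\partial_{y^i}f))\simeq0\qquad\forall\rho\in\cS[[\kappa]].
\end{equation}
For the generators $\xi_a$ we have $(f_s)^{\xi_a}=(f^{\xi_a})_s$, and the first term in \eqref{eq:fxi} is a spatial divergence. From \eqref{eq:charge} and \eqref{eq:grad} we get
\begin{equation}\label{eq:soft}
\rho\big([Q_a,Z_s(f)]\big)\simeq\kappa\,\pi(X_a)\rho(Z_s(f))\qquad\forall\rho\in\cS[[\kappa]].
\end{equation}

Next we compare different states. Let $\rho_*$ be the functional with $W_0=1$ and $W_n=0$ for $n\ge1$. Apply Lemma \ref{lem:decomp} to $\rho-\rho(1)\rho_*$ and evaluate on $Z_s(f)$. We have $\mathsf NZ_s(f)=0$, and the contribution of $\nu$ is negligible by Proposition \ref{prop:transfer} i). With \eqref{eq:soft} this gives
\[
\rho(Z_s(f))\simeq\rho(1)\rho_*(Z_s(f))+\kappa\sum_a\pi(X_a)\rho_a(Z_s(f)).
\]
The same formula applies to each $\rho_a$, and every iteration gains a power of $\kappa$. Hence
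\begin{equation}\label{eq:M}
\rho(Z_s(f))\simeq M(\rho)\,\rho_*(Z_s(f)),\qquad M(\rho)=\rho(1)+O(\kappa)\in\operatorname{End}(E)[[\kappa]].
\end{equation}
The matrix $M(\rho)$ does not depend on $s$ or $f$, and for scalars it equals $\rho(1)$.

It remains to find the time dependence in $\rho_*$. This functional is invariant under Euclidean motions, and $Z(f)$ does not depend on $h$. So $\rho_*(Z(f))$ depends only on $\int f\di^3\by$ and is an $O(3)$-invariant element of $E$. We can thus write $\rho_*(Z_s(f))=z(s)\mathbf 1$, where $\mathbf 1$ is the number $1$ or the identity matrix. Taking $\rho=\cT_r\rho_*$ in \eqref{eq:M} and using \eqref{eq:transfer}, we obtain for each fixed $r\ge0$
\begin{equation}\label{eq:mu}
z(s+r)\simeq\mu_rz(s),\qquad\mu_r=1+O(\kappa).
\end{equation}
Here $\mu_r$ is independent of $f$, and $\mu_r=1$ for scalars.

Set $\lambda=\log\mu_1$ and $\zeta(s)=e^{-\lambda s}z(s)$. Each coefficient of $e^{\pm\lambda s}$ is a polynomial in $s$, so $\zeta(s+1)\simeq\zeta(s)$. Summing the differences, we find that $\zeta_\infty(s)=\lim_n\zeta(s+n)$ exists, is continuous and $1$-periodic, and $\zeta\simeq\zeta_\infty$. By \eqref{eq:mu},
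\[
\zeta_\infty(s+r)=m_r\zeta_\infty(s),\qquad m_r=e^{-\lambda r}\mu_r=1+O(\kappa).
\]
Suppose that $\zeta_\infty$ is not identically zero and that $kr$ is an integer for some $k\in\mathbb{N}$. Periodicity gives $m_r^k=1$, and hence $m_r=1$. Thus every positive rational number is a period, and $\zeta_\infty$ is constant. By \eqref{eq:M},
\[
e^{-\lambda s}\omega(Z_s(f))\simeq\zeta_\infty M(\omega)\mathbf 1 .
\]
This proves ii). For scalars $\lambda=0$ and $M(\omega)=1$, so the limit does not depend on $\omega$.

Finally, $\partial_sZ_s(f)=-Z_s(\partial_tf)$. The result for $f$ and for $\partial_tf$ shows that the derivative of $e^{-\lambda s}\omega(Z_s(f))$ equals a constant up to a negligible term. This constant is zero, because the function itself is bounded. For scalars, the limit therefore vanishes on test functions of the form $\partial_tf$, and by \eqref{eq:grad} also on those of the form $\partial_{y^i}f$. Every test function with zero integral in the convex set $\cU_+$ is a sum of such derivatives. Hence the limit depends only on $\int f\di\mu$, which proves i).
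\end{proof}

\begin{rem}
A change of $\chi$ conjugates all $Z(f)$ by one invertible element of $\cA[[\kappa]]$. By Lemma \ref{lem:mult} this amounts to a change of the Hadamard state. Hence $c_\cO$ does not depend on the way in which the interaction is switched on, and the same $\lambda$ serves for all $\chi$.
\end{rem}

\section{Applications and examples}
In this section the observables are renormalised in any admissible way, for instance as in Theorem \ref{thm:existence}. We write $\langle\cO\rangle_s=\omega(R_V(\cO(f_s)))$, with $\int f\di\mu=1$.

\subsection{The effective Hubble rate}
In \cite{TW96} the expansion rate is read off from the expectation value of the metric, as the logarithmic derivative of its scale factor with respect to its proper time. With smeared fields this definition becomes
\[
a(s)^2=\tfrac13e^{2s}\langle q_{ii}\rangle_s,\qquad H_{\rm eff}(s)=\big(-\langle g_{00}\rangle_s\big)^{-1/2}\,\frac{\di}{\di s}\log a(s).
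\]
Since $\langle q_{ij}\rangle_s=\delta_{ij}+O(\kappa)$ and $\langle g_{00}\rangle_s=-1+O(\kappa)$, these are well defined power series.

\begin{cor}\label{cor:hubble}
In every Hadamard state and at each order in $\kappa$,
\[
H_{\rm eff}(s)=\frac{1+\lambda/2}{\sqrt{-c_{g_{00}}}}+O(s^Ne^{-s}),
\]
where $\lambda$ is the exponent of $q_{ij}$. The limit does not depend on the state.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} ii), $a(s)^2=e^{(2+\lambda)s}\alpha(s)$, where $\alpha=1+O(\kappa)$ has bounded coefficients and $\dot\alpha\simeq0$. Hence $\frac{\di}{\di s}\log a\simeq1+\lambda/2$. By Theorem \ref{thm:main} i), $\langle g_{00}\rangle_s\simeq c_{g_{00}}$.
\end{proof}

At late times, graviton loops thus shift the Hubble rate by a constant. No term of the form $\kappa^{n}s^k$ with $k\ge1$ appears.

\subsection{Curvature scalars and an example of secular growth}
The expansion rate can also be measured by the mean curvature $K$ of the slices of constant $t$. Theorem \ref{thm:main} i) applies to $K$, to all its renormalised powers, to the square of the shear and to the scalar curvature of the slices. It also applies to every polynomial invariant of the Riemann tensor and its covariant derivatives. All these quantities lose their dependence on the initial state at the rate $e^{-s}$, up to powers of $s$. This is a quantum version of the cosmic no-hair property, valid at all orders.

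The transformation law of the observable cannot be dropped. Take $\cO=\gamma_{ij}\gamma_{ij}$, which is invariant under rotations but is not a local scalar. The $\gamma\gamma$ block of $\Gamma_0$ is $\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-2\delta_{ij}\delta_{kl}$. By \eqref{eq:Hscaling} and Lemma \ref{lem:free}, already at order zero
\[
\langle\gamma_{ij}\gamma_{ij}\rangle_s=\frac{3s}{2\pi^2}+O(1).
\]
Undifferentiated factors of this kind occur in the vertices and in the expansion of $K$ and of the curvature. Theorem \ref{thm:main} shows that their growths cancel in the sum of the diagrams of each order.

\appendix
\section{Technical proofs}

\subsection{Proof of Lemma \ref{lem:WZ}}\label{app:WZ}
By the second property of $T$, the right hand side of \eqref{eq:AMWI} is $D_\delta S(F)$, where
\[
D_\delta A=i\langle\delta u,Pu\rangle\cdot A+\langle A^{(1)},J_Lu\rangle,\qquad J_L=iH_FL^\dagger P,
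\]
and $L^\dagger$ is the formal transpose. From $PH_F=i$ we get $PJ_L=-L^\dagger P$ and $J_{\tilde L}J_L=-J_{L\tilde L}$.

We have $[\delta,\tilde\delta]u=\tilde L\delta u-L\tilde\delta u$. The first order part of $[D_\delta,D_{\tilde\delta}]$ is the derivation $u\mapsto[J_{\tilde L},J_L]u=J_{[\tilde L,L]}u$. To compute the part of order zero, notice that the derivative of $\langle\tilde\delta u,Pu\rangle$ along $J_Lu$ is
\[
i\langle H_FL^\dagger Pu,\tilde L^\dagger Pu\rangle-\langle L\tilde\delta u,Pu\rangle .
\]
The first term is symmetric under the exchange of $\delta$ and $\tilde\delta$. Hence $[D_\delta,D_{\tilde\delta}]=D_{[\delta,\tilde\delta]}$. Since $D_\delta$ commutes with derivatives in $F$, \eqref{eq:AMWI} gives
\[
D_\delta D_{\tilde\delta}S(F)=S''(F)[Y_\delta(F),Y_{\tilde\delta}(F)]+S'(F)\big[Y_\delta'(F)[Y_{\tilde\delta}(F)]\big].
\]
Antisymmetrising, and using that $S'(F)$ is injective on local functionals, we obtain i).

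For ii), let $\delta u=Lu$, $A=S(F)$ and $\Sigma=\delta S_0$. The second derivative of the quadratic functional $\Sigma$ is $L^\dagger P+PL$, which vanishes near $\operatorname{supp}F$. Therefore $T(e^{iF}\otimes\Sigma)$ is given by Wick's theorem, with contractions $H_F$ between $\Sigma$ and $A$. This follows from causal factorisation by induction on the number of factors. The double contraction has the kernel
\[
H_F(L^\dagger P+PL)H_F=i(H_FL^\dagger+LH_F),
\]
which vanishes near $\operatorname{supp}F\times\operatorname{supp}F$ because $H_F$ is invariant under Euclidean motions. The other terms give
\[
S'(F)[\Sigma]=D_\delta A-\delta A+ikA,
\]
where the constant $k=T(\Sigma)-\Sigma$ does not depend on $F$. By covariance of $T$, $\delta A=S'(F)[\delta F]$. Comparison with \eqref{eq:AMWI} gives $\Delta_L(F)=k$. \qed

\subsection{Proof of Theorem \ref{thm:existence}}\label{app:existence}
Adjoin $f$ to the fields which generate $\cP$. Let $\mathfrak F$ be the space of the formal integrals $\int p\,\di\mu$ of such polynomials, at most linear in $f$. Two integrals are identified if they have the same functional derivatives. The shifts $\partial_a$ act on $\mathfrak F$.

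\begin{lem}\label{lem:poincare}
Let $b_a\in\mathfrak F$, $a=1,\dots,9$, transform like $\partial_a$ under $O(3)$ and have the ghost number of $\partial_a$. Assume that $\partial_ab_{a'}=\pm\partial_{a'}b_a$, with the minus sign when both shifts are odd. Then there is an $O(3)$-invariant $\Xi\in\mathfrak F$ of ghost number zero with $\partial_a\Xi=b_a$ for all $a$.
\end{lem}
\begin{proof}
We construct separately the part of $\Xi$ with $m\ge2$ fields and $d$ spatial derivatives. Such a part has the form
\[
\int\di t\,\di^3\bx\;e^{(3-d)t}\,\Xi_{A_1\dots A_m}(\partial_{x_1},\dots,\partial_{x_m})\,u^{A_1}(x_1)\cdots u^{A_m}(x_m)\Big|_{x_j=x}.
\]
The symbol $\Xi_{A_1\dots A_m}(p_1,\dots,p_m)$ is a graded symmetric polynomial in $p_j=(p_j^0,\mathbf p_j)$, homogeneous of degree $d$ in the $\mathbf p_j$. By integration by parts, the functional derivatives determine, and are determined by, the restriction of the symbol to the affine space
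\[
\Lambda=\Big\{\sum_j\mathbf p_j=0,\quad\sum_jp_j^0=d-3\Big\}.
\]
Up to the factor $m$, the shift $\partial_a$ sets $p_j=0$ for a leg $j$ with $A_j=a$.

Fix indices $A_1,\dots,A_m$ of total ghost number zero. Let $I$ be the set of the legs of type $\gamma_{ij}$ or $c^i$. The equations $\partial_a\Xi=b_a$ prescribe a polynomial on each face $\Lambda_j=\Lambda\cap\{p_j=0\}$ with $j\in I$. If all legs belong to $I$, they are all of type $\gamma_{ij}$, because the ghost number is zero. In that case invariance under $\bx\mapsto-\bx$ forces the data to vanish for odd $d$, so we may assume $d\ne3$.

The data agree on the intersection of two faces. For $m\ge3$ this is the hypothesis. For $m=2$ it is trivial, since two faces are disjoint when $d\neq3$. Let $b$ be the resulting function on the union of the faces.

Choose a leg $r$. For $J\subset I\setminus\{r\}$, let $\pi_J:\Lambda\to\Lambda$ add $\sum_{j\in J}p_j$ to $p_r$ and replace $p_j$ by $0$ for $j\in J$. Define the polynomial
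\[
\Xi_r=\sum_{\emptyset\ne J\subset I\setminus\{r\}}(-1)^{|J|+1}\,b\circ\pi_J .
\]
Let $j\in I\setminus\{r\}$. On $\Lambda_j$ the terms $J$ and $J\cup\{j\}$ cancel for every nonempty $J\not\ni j$. Only the term $\{j\}$ is left, so $\Xi_r=b$ on $\Lambda_j$.

If some leg $r$ is not in $I$, then $\Xi_r$ is the required symbol. Otherwise $d\ne3$ and we take
\[
\frac1{d-3}\sum_{r=1}^mp_r^0\,\Xi_r .
\]
On $\Lambda_j$ the term $r=j$ vanishes, and the other coefficients add up to one. Hence this polynomial equals $b$ on every face.

In both cases the degree in the spatial variables is $d$. Graded symmetrisation and averaging over $O(3)$ preserve the values on the faces.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:existence}}]
By locality, the functional derivatives of $B_\xi$ in the interior of $\{\varepsilon=1\}$ do not depend on $\varepsilon$. We may therefore regard $B_\xi$ as a formal integral over $\M$. We start from $(\cL^{\rm cl},\cO^{\rm cl})$. By the classical symmetry only the anomaly contributes to $B_\xi$, which is thus of order $\hbar$ and has no negative power of $\kappa$.

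Assume inductively that counterterms of order $\hbar$ have been added so that, for some $n\ge0$,
\[
B_\xi\equiv\kappa^nb_\xi+O(\kappa^{n+1})\qquad\forall\xi\in\mathfrak g .
\]
If $\xi$ is a Euclidean motion, then $B_\xi\equiv0$ by Lemma \ref{lem:WZ} ii) and the Euclidean covariance of $\cL$ and $\cO$. Hence $b_\xi$ depends only on $w_\xi$, and it suffices to consider $b_a=b_{\xi_a}$.

The variations $\delta_{\xi_a}$ commute with $\theta_s$. Conjugation by a translation changes them only by the generator of a translation. By covariance of the anomaly, the functional derivatives of $b_a$ are covariant under translations and under $\theta_s$. These maps act transitively on $\M$, so the functional derivatives have constant coefficients in the generators of $\cP$. Euler's formula for homogeneous polynomials then gives $b_a\in\mathfrak F$. The $O(3)$ covariance and the ghost number required in Lemma \ref{lem:poincare} are inherited from $T$.

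Let $F=\cL(\varepsilon)+\cO(f)$, abbreviate $Y_{\varepsilon\delta_\xi}$ by $Y_\xi$, and let $B^1_\xi(f)$ be the part of $B_\xi$ linear in $f$. Up to first order in $f$, \eqref{eq:B} gives
\[
Y_\zeta(F)=\cO(f^\zeta)+B_\zeta,\qquad Y_\xi'(F)[\cO(f^\zeta)]=\cO\big((f^\zeta)^\xi\big)+B^1_\xi(f^\zeta).
\]
Moreover, $(f^\zeta)^\xi-(f^\xi)^\zeta=f^{[\xi,\zeta]}$. Inserting these relations in Lemma \ref{lem:WZ} i), we obtain
\[
Y_\xi'(F)[B_\zeta]-Y_\zeta'(F)[B_\xi]+B^1_\xi(f^\zeta)-B^1_\zeta(f^\xi)\equiv B_{[\xi,\zeta]} .
\]
Where $\varepsilon=1$ we have $Y_\xi'(F)=\kappa^{-1}\partial_{w_\xi}+O(1)$. The coefficient of $\kappa^{n-1}$ in the last identity is therefore $\partial_ab_{a'}=\pm\partial_{a'}b_a$.

Lemma \ref{lem:poincare} provides $\Xi$ with $\partial_a\Xi=b_a$, and $\Xi$ is of order $\hbar$ because the $b_a$ are. Subtract $\kappa^{n+1}\Xi$ from $F$. The part without $f$ is a counterterm for $\cL$. The part linear in $f$ is, after integration by parts, a counterterm for $\cO$. This changes $B_{\xi_a}$ by $-\kappa^nb_a+O(\kappa^{n+1})$ and completes the inductive step.

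Each order in $\kappa$ is modified only once, so the procedure defines an admissible pair. The counterterms for $\cL$ are constructed from the part of $B_\xi$ without $f$. Hence they do not depend on the observable.
\end{proof}

\end{document}
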